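\documentclass{article}

\usepackage{amsmath, amsthm, amssymb}
\usepackage{enumerate}
\usepackage[ruled, vlined, linesnumbered]{algorithm2e}
\usepackage[top = 2.5cm, bottom = 2.5cm, left = 3cm, right = 3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}{Assumption}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\st}{\operatorname{st}}
\newcommand{\ip}[1]{\left\langle #1 \right\rangle}
\newcommand{\norm}[1]{\left\| #1 \right\|}

\title{Optimal Depth at Optimal Work: A Level Method for Parallel Convex Optimization over Arbitrary Convex Bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
A convex function on a $d$-dimensional convex body can be minimized with about $d$ subgradient queries, but the classical methods issue these queries one after another.
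We determine how many rounds are needed when $q$ queries can be made at once.
For every fixed relative accuracy $\varepsilon \leq 1/4$ and every $q$ polynomial in $d$, the worst-case number of rounds over all convex bodies is $d/q + \sqrt{d}$, up to polylogarithmic factors.
In particular, one algorithm attains both the optimal depth $\widetilde{\Theta}(\sqrt{d})$ and the optimal work $\widetilde{\Theta}(d)$.
It is a level method that follows the Steiner point of its localization set, which moves slowly enough for one batch of Gaussian queries to supply many successive cuts.
The matching lower bound holds on the simplex and raises Nemirovski's exponent at fixed accuracy from $1/3$ to $1/2$.
Our upper bounds are polynomial in $1/\varepsilon$, and we do not claim that this dependence is optimal.
\end{abstract}

\section{Introduction}

The sequential complexity of general convex optimization has long been understood \cite{NY83}.
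The center-of-gravity method reaches relative accuracy $\varepsilon$ with $O(d \log (1/\varepsilon))$ first-order queries on any convex body in $\R^d$, and the linear dependence on $d$ cannot be improved in the worst case.
Each query of this method, however, is chosen after the previous answer has arrived.
When an evaluation is expensive and many processors are available, the running time is governed by the number of rounds of queries, called the \emph{depth}.
The total cost is governed by the number of queries, called the \emph{work}.

We study both quantities for the general convex problem
\begin{equation}
\label{opt:main}
f^\star := \min_{x \in K} f(x),
\end{equation}
where $K \subset \R^d$ is a known convex body and $f : K \to [0,1]$ is an unknown convex function.
Neither smoothness nor a Lipschitz bound is assumed, and $K$ need not be symmetric.
The normalization of $f$ means that errors are measured relative to a bound on its variation over $K$.
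This is the affine-invariant class for which the center-of-gravity method is optimal.

Nemirovski \cite{Nem94} asked how far the depth of nonsmooth convex optimization can be reduced by making $q$ queries in each round.
Bubeck et al.\ \cite{BJLLS19}, working on the Euclidean ball, raised the further question of how much work an algorithm of optimal depth must perform.
To our knowledge, both questions are unanswered in the literature for problem~\eqref{opt:main}, even at a fixed accuracy.
This paper answers them in that regime.

\subsection{Related works}

Nemirovski \cite{Nem94} proved that, on the cube, polynomially many queries per round still require $\widetilde{\Omega}(d^{1/3})$ rounds at fixed accuracy.
His hard function is a maximum of affine pieces with decreasing offsets.
Lower bounds of this type for randomized algorithms and other norms appear in \cite{BS18, DG20}.
By adding a wall function, Bubeck et al.\ \cite{BJLLS19} obtained $\widetilde{\Omega}(\sqrt{d})$ rounds on the Euclidean ball.
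Their bound needs an accuracy of roughly $d^{-1/4}$, as it must, since the subgradient method reaches any fixed accuracy on the ball in $O(1)$ steps.

The known parallel algorithms are based on randomized smoothing.
For $1$-Lipschitz functions on the Euclidean unit ball, Duchi et al.\ \cite{DBW12} achieved depth $O(d^{1/4} \varepsilon^{-1})$.
Bubeck et al.\ \cite{BJLLS19} achieved depth $\widetilde{O}(d^{1/3} \varepsilon^{-2/3})$ by reweighting a Gaussian sample so that it describes the smoothed function on a whole ball.
The work and the computational depth of this approach were subsequently reduced in \cite{CJJ23, JST24}, and it was adapted to $\ell_\infty$-Lipschitz functions in \cite{CGJS23}.
These guarantees depend on the Euclidean radius of the domain.
Applying the Euclidean bound to \eqref{opt:main} in John's position gives, at fixed accuracy, depth $\widetilde{O}(d^{2/3})$ for symmetric bodies and only $\widetilde{O}(d)$ for general ones.

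Our method also draws on work outside parallel optimization.
Level methods are due to Lemar\'echal et al.\ \cite{LNN95}, and we use the averaging step of Lan's accelerated version \cite{Lan15}.
The small total movement of Steiner points of nested sets was established by Bubeck et al.\ \cite{BKLLS20} for convex body chasing.
Related sequential methods that exploit the shape of the domain beyond its radius were recently developed for mismatched geometries \cite{BGMM26, LGD26}.
To treat nonsymmetric bodies, we rely on the geometric estimates of Bizeul and Klartag \cite{BK25} and E.~Milman \cite{Mil15}.

\subsection{Contributions}

We first develop a batched Steiner level (BSL) method for problem~\eqref{opt:main}.
On every convex body and for every $q \geq 1$, it reaches accuracy $\varepsilon$ with
\begin{equation*}
\widetilde{O} \left( \frac{d}{q \varepsilon^2} + \sqrt{\frac{d}{\varepsilon}} \right) \mbox{ rounds}
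\quad \mbox{and} \quad
\widetilde{O} \left( \frac{d}{\varepsilon^2} \right) \mbox{ queries},
\end{equation*}
where $\widetilde{O}$ hides powers of $\log (d/\varepsilon)$.
Both bounds come from one quantity, the length of the path traced by the Steiner points.
This length controls the total violation of the cuts, and hence the work.
It also controls how often a batch of queries must be replaced, and hence the depth.

We then show that accuracy $1/4$ on the simplex requires $\Omega(\sqrt{d / \log (qd)})$ rounds and $\Omega(d / \log d)$ queries, even for randomized algorithms.
No wall function is needed, because the nonnegativity constraints prevent a query from raising a hidden affine piece.

Together, these results show that the parallel complexity of \eqref{opt:main} at fixed accuracy is $\widetilde{\Theta}(d/q + \sqrt{d})$ for all polynomially bounded $q$.
The bounds do not match when $\varepsilon$ is polynomially small in $d$.
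In particular, we do not resolve the original Euclidean form of the question in \cite{BJLLS19}, which concerns that range.

\subsection{Organization}

Section~\ref{sec:model} specifies the oracle model and collects the geometric tools.
Section~\ref{sec:algorithm} describes BSL, and Section~\ref{sec:convergence} bounds its error, depth and work.
The lower bounds and the resulting characterization are proved in Section~\ref{sec:lower}.
Section~\ref{sec:conclusion} lists the questions that remain.

\section{Model analysis}
\label{sec:model}

We place $K$ in a position where a Gaussian vector fits inside a small multiple of it, while its Gaussian width is nearly linear in $d$.
The first property allows a large smoothing radius, and the second limits the movement of Steiner points.

\subsection{Blanket assumptions}

We write $\ip{\cdot, \cdot}$ and $\norm{\cdot}$ for the Euclidean inner product and norm, $B$ for the Euclidean unit ball, and $a_+ := \max \{a, 0\}$.
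The symbol $g$ denotes a standard Gaussian vector in $\R^d$.
Logarithms are natural unless a base is shown.

\begin{assumption}
\label{asmp:main}
\mbox{}
\begin{enumerate}[(i)]
\item The set $K \subset \R^d$ is compact and convex with nonempty interior, and it is known to the algorithm.
\item The function $f : K \to [0,1]$ is continuous and convex.
\item A query at a point $y \in \operatorname{int} K$ returns $f(y)$ and a subgradient $\xi \in \partial f(y)$.
\end{enumerate}
\end{assumption}

As usual in oracle complexity, computation between queries is not charged.

\begin{definition}
A $q$-parallel algorithm submits at most $q$ queries in each round, chosen from its random seed and the answers of earlier rounds.
Let $\cR(K, q, \varepsilon)$ be the least $R$ for which some $q$-parallel algorithm uses at most $R$ rounds and, for every function and oracle satisfying Assumption~\ref{asmp:main}, returns $x \in K$ with $f(x) - f^\star \leq \varepsilon$ with probability at least $2/3$.
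We set $\cR_d(q, \varepsilon) := \sup_K \cR(K, q, \varepsilon)$, where $K$ ranges over the convex bodies in $\R^d$.
\end{definition}

\subsection{Position of the feasible set}

For a nonempty compact convex set $L$, let $h_L(v) := \max_{x \in L} \ip{v, x}$ be its support function.
When $0 \in \operatorname{int} K$, let $p_K(x) := \inf \{ t > 0 \mid x \in tK \}$ be the gauge of $K$.
The following result, known as the $MM^*$ estimate, is the only deep fact that we use without proof.

\begin{lemma}[{\cite{BK25, Mil15}}]
\label{lem:MM}
There are absolute constants $C, \alpha > 0$ such that every convex body in $\R^d$ has an invertible affine image $K$ with $0 \in \operatorname{int} K$ and
\begin{equation*}
\E\, p_K(g) \cdot \E\, h_K(g) \leq C d \log^\alpha (d + 1).
\end{equation*}
\end{lemma}

The isotropic position has this property, with the first factor estimated in \cite{BK25} and the second in \cite{Mil15}.
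For symmetric bodies the lemma is classical and holds with $\alpha = 1$ \cite{Pis89}.
For the simplex it is elementary.
Indeed, a centered regular simplex of inradius $1$ has $d + 1$ facets and $d + 1$ vertices of norm $d$, so the product is at most $2 d \log (d + 1)$.

Assumption~\ref{asmp:main} is invariant under invertible affine maps.
Until the end of Section~\ref{sec:convergence}, we therefore assume that $0 \in \operatorname{int} K$, write $p := p_K$, and rescale so that
\begin{equation}
\label{eq:position}
\E\, p(g) = 1, \qquad w := \max \{ d, \, \E\, h_K(g) \}.
\end{equation}
All estimates will be stated in terms of $w$.
Lemma~\ref{lem:MM} is used only to ensure that $w = \widetilde{O}(d)$.

\begin{lemma}
\label{lem:position}
Under \eqref{eq:position}, we have $\frac{1}{3} B \subseteq K \subseteq 3 w B$.
Moreover, $\Prob ( p(g) > 4 \lambda ) \leq e^{-\lambda^2/2}$ for every $\lambda \geq 1$.
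\end{lemma}

\begin{proof}
For a unit vector $v$, it holds that $\ip{g, v}_+ \leq p(g) h_K(v)$.
Taking expectations gives $h_K(v) \geq 1/\sqrt{2\pi} \geq 1/3$, which is the first inclusion.
For $x \in K$, we have $\ip{g, x}_+ \leq h_K(g)$, and hence $\norm{x} \leq \sqrt{2\pi}\, w \leq 3w$.
By the first inclusion, the sublinear function $p$ is $3$-Lipschitz.
Gaussian concentration then yields $\Prob(p(g) > 1 + 3\lambda) \leq e^{-\lambda^2/2}$.
\end{proof}

\subsection{Movement of Steiner points}

The Steiner point of a nonempty compact convex set $L$ is
\begin{equation*}
\st(L) := \E\, \nabla h_L(g) = \E \left[ g\, h_L(g) \right],
\end{equation*}
where the equality is Gaussian integration by parts.
Almost surely, $\nabla h_L(g)$ is the maximizer of $\ip{g, \cdot}$ over $L$.
Therefore $\st(L) \in L$.

The next lemma is the movement bound of \cite{BKLLS20}, expressed through the Gaussian width of $K$.
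We include a proof of the form that we need.

\begin{lemma}
\label{lem:steiner}
Let $K \supseteq L_1 \supseteq \dotsb \supseteq L_{N+1}$ be nonempty compact convex sets.
Then, for every $\lambda > 0$,
\begin{equation*}
\sum_{t=1}^N \norm{\st(L_t) - \st(L_{t+1})} \leq \left( \lambda + 7 N e^{-\lambda^2/4} \right) w.
\end{equation*}
\end{lemma}

\begin{proof}
Put $D_t := h_{L_t}(g) - h_{L_{t+1}}(g)$, so that $0 \leq D_t \leq h_K(g) + h_K(-g)$.
By Lemma~\ref{lem:position}, $h_K$ is $3w$-Lipschitz.
The Gaussian Poincar\'e inequality gives $\E\, h_K(g)^2 \leq 10 w^2$, and hence $(\E D_t^2)^{1/2} \leq 7w$.
For any unit vector $v$, we have
\begin{equation*}
\E (\ip{v, g} - \lambda)_+^2 = \frac{1}{\sqrt{2\pi}} \int_0^\infty u^2 e^{-(u + \lambda)^2/2} \, du \leq e^{-\lambda^2/2}.
\end{equation*}
Since $D_t \geq 0$, the Cauchy--Schwarz inequality shows that
\begin{equation*}
\ip{v, \st(L_t) - \st(L_{t+1})}
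= \E \left[ \ip{v, g} D_t \right]
\leq \lambda\, \E D_t + \E \left[ (\ip{v, g} - \lambda)_+ D_t \right]
\leq \lambda\, \E D_t + 7 w e^{-\lambda^2/4}.
\end{equation*}
We maximize over $v$ and sum over $t$.
The sum of the $\E D_t$ equals $\E\, h_{L_1}(g) - \E\, h_{L_{N+1}}(g)$, which is at most $w$ because $\E\, h_{L_{N+1}}(g) \geq 0$.
\end{proof}

\section{Algorithm design}
\label{sec:algorithm}

BSL simulates a sequential cutting-plane method, one cut at a time, from answers that were requested in advance.
Its main component is a test that receives a level $\ell$ and looks for a point whose value is not much larger than $\ell$.

\subsection{Parameter setting}

Fix $\varepsilon \in (0, 1/4]$ and an integer $q \geq 1$.
We define
\begin{equation}
\label{eq:param1}
\delta := \frac{\varepsilon}{20}, \qquad
\Lambda := \frac{w}{\delta}, \qquad
\lambda := 6 \sqrt{\log \Lambda}, \qquad
\sigma := \frac{\delta}{8 \lambda}, \qquad
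\rho := \frac{\sigma}{\lambda}.
\end{equation}
Here, $\sigma$ is the scale of the Gaussian perturbations, and $\rho$ is the radius within which a batch remains usable.
The averaging weight $\tau$, the batch size $b$ and the number of stages $T$ are
\begin{equation}
\label{eq:param2}
\tau := \min \left\{ \sqrt{\frac{\delta}{w}}, \, \frac{q \delta^2}{17 \lambda w} \right\}, \qquad
b := \left\lceil \frac{17 \lambda w \tau}{\delta^2} \right\rceil, \qquad
T := \left\lceil \frac{\log (2 \Lambda)}{\tau} \right\rceil,
\end{equation}
and $N := T b$ is the number of simulated steps.
Since $17 \lambda w \tau / \delta^2$ lies in $[1, q]$, we have
\begin{equation}
\label{eq:sizes}
b \leq q, \qquad b \leq \frac{34 \lambda w \tau}{\delta^2}, \qquad T \leq \frac{\lambda^2}{\tau}.
\end{equation}
Furthermore, $\Lambda \geq 80$ implies $10 \leq \lambda \leq \Lambda$, and thus $N \leq 34 \lambda^3 w / \delta^2 \leq 34 \Lambda^5$.
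Using $e^{-\lambda^2/4} = \Lambda^{-9}$ and $\sqrt{d} \leq \delta \Lambda$, we obtain
\begin{equation}
\label{eq:tails}
7 N e^{-\lambda^2/4} \leq 1, \qquad 12 \sqrt{d}\, e^{-\lambda^2/4} \leq \delta.
\end{equation}

\subsection{Algorithmic framework}

The level test is stated in Algorithm~\ref{alg:test}.
It works in the shrunken body $X := (1 - 2\delta) K$ and maintains a localization set $L_t \subseteq X$ with Steiner point $z_t$.
Step $t$ needs first-order information near the point $m_t = (1 - \tau) x_k + \tau z_t$, where $x_k$ is held fixed throughout stage $k$.
Within a stage, a displacement of $z_t$ therefore moves $m_t$ by only a $\tau$-fraction of that distance.
The test queries Gaussian perturbations of an anchor $c_t$ and keeps reading from the same batch until the stage ends or $m_t$ leaves the ball of radius $\rho$ around the anchor.

\begin{algorithm}[t]
\caption{Level test of the batched Steiner level (BSL) method.}
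\label{alg:test}
\KwIn{A level $\ell \geq 0$ and the parameters in \eqref{eq:param1}--\eqref{eq:param2}.}
Draw independent standard Gaussian vectors $g_1, \dotsc, g_N$, and set $x_0 = 0$ and $L_1 = X$\;
\For{$k = 0, 1, \dotsc, T - 1$}{
  \For{$t = kb + 1, \dotsc, (k+1) b$}{
    Set $z_t = \st(L_t)$ and $m_t = (1 - \tau) x_k + \tau z_t$\;
    \eIf{$t = kb + 1$ or $\norm{m_t - c_{t-1}} > \rho$}{
      Set $c_t = m_t$ and discard all unread answers\;
      In one round, query $c_t + \sigma g_u$ for all $t \leq u \leq (k+1) b$ with $p(g_u) \leq 4 \lambda$\;
    }{
      Set $c_t = c_{t-1}$\;
    }
    Set $y_t = c_t + \sigma g_t$\;
    \eIf{$p(g_t) \leq 4 \lambda$}{
      Read the stored answer $(f(y_t), \xi_t)$\;
      Set $L_{t+1} = \{ z \in L_t \mid f(y_t) + \ip{\xi_t, z - m_t} \leq \ell \}$\;
    }{
      Set $L_{t+1} = L_t$\;
    }
    \lIf{$L_{t+1} = \emptyset$}{\Return the point $0$}
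  }
  Set $x_{k+1} = \frac{1}{b} \sum_{t = kb+1}^{(k+1)b} m_t$\;
}
\KwOut{$x_T$.}
\end{algorithm}

By convexity, all the points $x_k$, $z_t$, $m_t$ and $c_t$ lie in $X$.
Every queried point has gauge at most $1 - 2\delta + 4 \lambda \sigma = 1 - 3\delta/2$, so it lies in the interior of $(1 - \delta) K$.

\subsection{Search over levels}
\label{subsec:search}

BSL finds a suitable level by bisection.
Let $I := \lceil \log_{4/3} (1/\varepsilon) \rceil$ and $J := \lceil \log_2 (3I) \rceil$.
The method starts from $\hat{x} = 0$, $u_- = 0$ and $u_+ = f(0)$, and it repeats the following steps while $u_+ - u_- > \varepsilon$.
\begin{enumerate}[(i)]
\item Set $\ell = (u_- + u_+)/2$. Run Algorithm~\ref{alg:test} independently $J$ times, and query $f$ at each output.
\item If some output $x$ satisfies $f(x) \leq \ell + 5\delta$, set $\hat{x} = x$ and $u_+ = f(x)$. Otherwise, set $u_- = \ell - 2\delta$.
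\end{enumerate}
The final output is $\hat{x}$.
The value $u_-$ never decreases, because $\ell - u_- > 10 \delta$.
Hence every tested level is nonnegative.

\section{Convergence analysis}
\label{sec:convergence}

We first bound the cost of one level test and then show that it succeeds with constant probability whenever $\ell \geq f^\star + 2\delta$.
Assumption~\ref{asmp:main} and the normalization \eqref{eq:position} are in force throughout this section.
We write $z_{t+1} := \st(L_{t+1})$ whenever $L_{t+1}$ is nonempty, including for $t = N$.

\subsection{Cost of a level test}

The following bounds hold for every level and every realization of the Gaussian vectors.

\begin{lemma}
\label{lem:cost}
The Steiner points generated by Algorithm~\ref{alg:test} satisfy
\begin{equation}
\label{eq:movement}
\sum_{t \,:\, L_{t+1} \neq \emptyset} \norm{z_{t+1} - z_t} \leq 2 \lambda w.
\end{equation}
The algorithm uses at most $17 \lambda^3 / \tau$ rounds, at most $q$ queries in each round, and at most $578 \lambda^4 w / \delta^2$ queries in total.
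\end{lemma}

\begin{proof}
The estimate \eqref{eq:movement} follows from Lemma~\ref{lem:steiner} and \eqref{eq:tails}.
At most $T$ rounds are launched at the beginning of a stage.
Any other round is launched only after $m_t$ has traveled a distance larger than $\rho$ since the preceding round of the same stage.
Within a stage, $m_{t+1} - m_t = \tau (z_{t+1} - z_t)$.
The number of these additional rounds is therefore at most
\begin{equation*}
\frac{2 \lambda w \tau}{\rho} = \frac{16 \lambda^3 w \tau}{\delta} \leq \frac{16 \lambda^3}{\tau},
\end{equation*}
where we used $\tau^2 \leq \delta / w$.
Each round contains at most $b$ queries, so the remaining assertions follow from \eqref{eq:sizes}.
\end{proof}

\subsection{Validity and violation of the cuts}

We next check that a sufficiently high level never empties the localization set.

\begin{lemma}
\label{lem:valid}
Let $x^\star$ be a minimizer of \eqref{opt:main}.
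If $\ell \geq f^\star + 2\delta$, then $x^\circ := (1 - 2\delta) x^\star$ belongs to $L_t$ for all $1 \leq t \leq N + 1$.
\end{lemma}

\begin{proof}
Clearly $x^\circ \in L_1$.
If a cut is made at step $t$, then $p(g_t) \leq 4\lambda$ and $\norm{c_t - m_t} \leq \rho$.
Lemma~\ref{lem:position} gives
\begin{equation*}
p(y_t - m_t) \leq \sigma p(g_t) + 3 \norm{c_t - m_t} \leq 4 \lambda \sigma + 3 \rho \leq \delta.
\end{equation*}
Thus $x^\circ + y_t - m_t$ lies in $(1 - 2\delta) x^\star + 2 \delta K \subseteq K$.
By the subgradient inequality, convexity and $0 \leq f \leq 1$,
\begin{equation*}
f(y_t) + \ip{\xi_t, x^\circ - m_t} \leq f(x^\circ + y_t - m_t) \leq (1 - 2\delta) f^\star + 2\delta \leq \ell.
\end{equation*}
Hence $x^\circ$ survives the cut.
\end{proof}

The analysis uses a smoothed objective that the algorithm never evaluates.
For $y \in (1 - \delta) K$, the ball $y + \frac{\delta}{3} B$ is contained in $K$.
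Every $\xi \in \partial f(y)$ therefore satisfies $\norm{\xi} \leq G := 3/\delta$.
Define
\begin{equation*}
\bar{f}(x) := \sup \left\{ f(y) + \ip{\xi, x - y} \;\middle|\; y \in (1 - \delta) K, \; \xi \in \partial f(y) \right\},
\qquad
F(x) := \E\, \bar{f}(x + \sigma g).
\end{equation*}
The function $\bar{f}$ is convex and $G$-Lipschitz on $\R^d$, and it agrees with $f$ on $(1 - \delta) K$.
The function $F$ is convex and differentiable, with $\nabla F(x) = \E\, \nabla \bar{f}(x + \sigma g)$.
Jensen's inequality and $G \sigma \leq 1$ give
\begin{equation}
\label{eq:F}
F \geq f \mbox{ on } X, \qquad F(0) \leq 1 + \sqrt{d} \leq 2w.
\end{equation}

Let $\E_t$ denote conditional expectation given $g_1, \dotsc, g_{t-1}$.
Algorithm~\ref{alg:test} does not use an answer before reading it.
Consequently, $L_t$, $z_t$, $m_t$ and $c_t$ are determined by the answers at $y_1, \dotsc, y_{t-1}$ and the vectors $g_1, \dotsc, g_{t-1}$.
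By induction, each $y_t$ has a conditional density, so $\xi_t = \nabla \bar{f}(y_t)$ almost surely whenever it is read.
Thus $L_t$, $z_t$, $m_t$ and $c_t$ are almost surely functions of $g_1, \dotsc, g_{t-1}$, even though $y_t$ may have been submitted at an earlier step.

The next lemma shows that the Steiner point must move whenever the linearization of $F$ at $m_t$ exceeds the level at $z_t$.
Its proof uses the Gaussian change of measure from \cite{BJLLS19, CJJ23}.

\begin{lemma}
\label{lem:violation}
If $\ell \geq f^\star + 2\delta$, then for every $1 \leq t \leq N$, almost surely,
\begin{equation*}
F(m_t) + \ip{\nabla F(m_t), z_t - m_t} - \ell \leq e\, G\, \E_t \norm{z_{t+1} - z_t} + \delta.
\end{equation*}
\end{lemma}

\begin{proof}
Lemma~\ref{lem:valid} ensures that all the Steiner points are defined.
Put
\begin{equation*}
\varphi(y) := \bar{f}(y) + \ip{\nabla \bar{f}(y), z_t - m_t} - \ell, \qquad
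a := \frac{m_t - c_t}{\sigma}, \qquad
W := e^{\ip{a, g_t} - \norm{a}^2/2}.
\end{equation*}
The rule for changing anchors guarantees $\norm{a} \leq 1/\lambda$.
The left-hand side of the assertion is the mean of $\varphi$ under the Gaussian distribution with center $m_t$ and covariance $\sigma^2 I_d$.
Moving the center to $c_t$, we can write this mean as $\E_t [W \varphi(y_t)]$.
We split the expectation according to the event
\begin{equation*}
A := \{ p(g_t) \leq 4\lambda \} \cap \{ \ip{a, g_t} \leq 1 \}.
\end{equation*}

On $A$, we have $W \leq e$, and a cut is made at step $t$.
Since $z_{t+1} \in L_{t+1}$, it holds that $f(y_t) + \ip{\xi_t, z_{t+1} - m_t} \leq \ell$.
Therefore $\varphi(y_t) \leq \ip{\xi_t, z_t - z_{t+1}} \leq G \norm{z_{t+1} - z_t}$, and
\begin{equation}
\label{eq:onA}
\E_t \left[ W \varphi(y_t) \mathbf{1}_A \right] \leq e\, G\, \E_t \norm{z_{t+1} - z_t}.
\end{equation}

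The complement of $A$ has conditional probability at most $2 e^{-\lambda^2/2}$, by Lemma~\ref{lem:position} and $\norm{a} \leq 1/\lambda$.
The convexity of $\bar{f}$, together with $\ell \geq 0$, $\rho \leq \sigma$ and $G\sigma \leq 1$, gives
\begin{equation*}
\varphi(y_t) \leq \bar{f}(z_t + y_t - m_t) \leq f(z_t) + G \norm{y_t - m_t} \leq 2 + \norm{g_t}.
\end{equation*}
Moreover, $(\E_t W^4)^{1/4} = e^{3 \norm{a}^2/2} \leq 2$, and $(\E (2 + \norm{g})^4)^{1/4} \leq 2 + (d^2 + 2d)^{1/4} \leq 4 \sqrt{d}$.
H\"older's inequality with exponents $4$, $4$ and $2$ now yields
\begin{equation}
\label{eq:offA}
\E_t \left[ W \varphi(y_t) \mathbf{1}_{A^c} \right] \leq 8 \sqrt{2 d}\, e^{-\lambda^2/4} \leq \delta,
\end{equation}
where the last step is \eqref{eq:tails}.
Adding \eqref{eq:onA} and \eqref{eq:offA} proves the lemma.
\end{proof}

\subsection{Descent across stages}

We can now charge the error of the whole test to the path length in \eqref{eq:movement}.

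\begin{lemma}
\label{lem:descent}
If $\ell \geq f^\star + 2\delta$, then Algorithm~\ref{alg:test} returns $x_T$, and $f(x_T) \leq \ell + 5\delta$ with probability at least $1/2$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:valid}, the algorithm does not stop early.
Let $t$ be a step of stage $k$.
We multiply the inequality $F(m_t) \leq F(x_k) + \ip{\nabla F(m_t), m_t - x_k}$ by $1 - \tau$ and use $(1 - \tau)(m_t - x_k) = \tau (z_t - m_t)$.
This gives
\begin{equation*}
F(m_t) - \ell \leq (1 - \tau) \left( F(x_k) - \ell \right) + \tau \left( F(m_t) + \ip{\nabla F(m_t), z_t - m_t} - \ell \right).
\end{equation*}
Averaging over the stage, and applying the convexity of $F$ and Lemma~\ref{lem:violation}, we obtain
\begin{equation*}
F(x_{k+1}) - \ell \leq (1 - \tau) \left( F(x_k) - \ell \right) + \tau \delta + \frac{e G \tau}{b} \sum_{t = kb+1}^{(k+1)b} \E_t \norm{z_{t+1} - z_t}.
\end{equation*}
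We unroll this recursion and use \eqref{eq:F} and $\tau \sum_{j \geq 0} (1 - \tau)^j = 1$.
Almost surely,
\begin{equation*}
f(x_T) - \ell \leq 2 w (1 - \tau)^T + \delta + Y,
\qquad
Y := \frac{e G \tau}{b} \sum_{t=1}^N \E_t \norm{z_{t+1} - z_t}.
\end{equation*}
The choice of $T$ gives $2 w (1 - \tau)^T \leq \delta$.
The random variable $Y$ is nonnegative, and \eqref{eq:movement} and \eqref{eq:param2} imply
\begin{equation*}
\E\, Y \leq \frac{e G \tau}{b} \cdot 2 \lambda w \leq \frac{17 \lambda w \tau}{b \delta} \leq \delta.
\end{equation*}
By Markov's inequality, $Y \leq 3\delta$ with probability at least $1/2$.
\end{proof}

\subsection{Round and query complexity}

It remains to account for the search over levels.

\begin{theorem}
\label{thm:upper}
Suppose that Assumption~\ref{asmp:main} and \eqref{eq:position} hold, and let $\varepsilon \in (0, 1/4]$ and $q \geq 1$.
Then BSL is a $q$-parallel algorithm, and its output satisfies $f(\hat{x}) - f^\star \leq \varepsilon$ with probability at least $2/3$.
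On every run, it uses
\begin{equation*}
O \left( \left( \frac{w}{q \varepsilon^2} + \sqrt{\frac{w}{\varepsilon}} \right) \log^4 \frac{w}{\varepsilon} \right) \mbox{ rounds}
\quad \mbox{and} \quad
O \left( \frac{w}{\varepsilon^2} \log^4 \frac{w}{\varepsilon} \right) \mbox{ queries}.
\end{equation*}
Every convex body has a position in which $w = O(d \log^\alpha (d+1))$, where $\alpha$ is the constant of Lemma~\ref{lem:MM}.
\end{theorem}

\begin{proof}
An iteration of Subsection~\ref{subsec:search} replaces a gap $\Gamma = u_+ - u_- > 20 \delta$ by a gap of at most $\Gamma/2 + 5\delta \leq 3\Gamma/4$.
The initial gap is at most $1$, so there are at most $I$ iterations.

The inequality $u_- \leq f^\star$ holds initially.
It can be destroyed only in an iteration where $\ell > f^\star + 2\delta$ and all $J$ outputs have values larger than $\ell + 5\delta$.
By Lemma~\ref{lem:descent}, this has conditional probability at most $2^{-J} \leq 1/(3I)$ in each iteration.
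With probability at least $2/3$, the method therefore terminates with $f(\hat{x}) = u_+ \leq u_- + \varepsilon \leq f^\star + \varepsilon$.

In total there are at most $IJ = O(\log^2 (1/\varepsilon))$ level tests and at most $IJ + 1$ further queries.
The stated costs follow from Lemma~\ref{lem:cost}, because $\lambda^2 = O(\log (w/\varepsilon))$ and
\begin{equation*}
\frac{1}{\tau} \leq \sqrt{\frac{w}{\delta}} + \frac{17 \lambda w}{q \delta^2}.
\end{equation*}
The last assertion is Lemma~\ref{lem:MM} after rescaling.
\end{proof}

For fixed $\varepsilon$ and $q = \lceil \sqrt{d} \rceil$, Theorem~\ref{thm:upper} gives depth $\widetilde{O}(\sqrt{d})$ with the same work as the center-of-gravity method, up to logarithmic factors.

\section{Lower bounds}
\label{sec:lower}

We now show that neither the depth nor the work of BSL can be improved at fixed accuracy by more than logarithmic factors.
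Both bounds are proved on the simplex
\begin{equation*}
\Delta := \left\{ x \in \R^d \;\middle|\; x \geq 0, \; \textstyle\sum_{i=1}^d x_i \leq 1 \right\}.
\end{equation*}
In this section, subscripts on $x$ denote coordinates.

\subsection{Hard instances}

For an integer $1 \leq n \leq d$ and an injection $\pi : \{1, \dotsc, n\} \to \{1, \dotsc, d\}$, we define
\begin{equation*}
f_\pi(x) := \max_{0 \leq j \leq n} \psi_j(x),
\qquad
\psi_0(x) := 0,
\qquad
\psi_j(x) := 1 - \frac{j}{2n} - n\, x_{\pi(j)} \quad (1 \leq j \leq n).
\end{equation*}
The decreasing offsets are those of Nemirovski \cite{Nem94}.
Hiding the pieces in randomly ordered coordinates is in the spirit of the parallel search lower bounds of Karp et al.\ \cite{KUW88}.

The function $f_\pi$ is convex and maps $\Delta$ into $[0,1]$.
It vanishes at the point whose coordinates equal $1/n$ on the range of $\pi$ and $0$ elsewhere, so $f_\pi^\star = 0$.
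The oracle returns the value and the gradient of the active piece with the smallest index.
We draw $\pi$ uniformly at random.
After fixing the random seed, it suffices to bound the success probability of deterministic algorithms under this distribution.

\subsection{Work and depth}

The bound on the work follows by counting transcripts.

\begin{lemma}
\label{lem:work}
Let $d \geq 8$.
Any algorithm that reaches accuracy $1/4$ on $\Delta$ with probability at least $2/3$ must, in the worst case, make at least $(\lfloor d/8 \rfloor - 1) / (2 \log_2 d)$ queries, however many rounds it uses.
\end{lemma}

\begin{proof}
Take $n = \lfloor d/8 \rfloor$.
If $f_\pi(x) \leq 1/4$, then $x_{\pi(j)} \geq 1/(4n)$ for all $1 \leq j \leq n$.
A fixed point of $\Delta$ has at most $4n \leq d/2$ coordinates of this size.
It is therefore accurate for at most a $2^{-n}$ fraction of the injections.

The answer to a given query is determined by the index $j$ of the returned piece and, when $j \geq 1$, by $\pi(j)$.
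It takes at most $nd + 1 \leq d^2$ values.
A deterministic algorithm with at most $Q$ queries thus has at most $d^{2Q}$ possible outputs, and it succeeds with probability at most $d^{2Q} 2^{-n}$.
For this to reach $2/3$, we need $2 Q \log_2 d \geq n - 1$.
\end{proof}

For the depth, the key observation is that no query in $\Delta$ can push a piece above its value at the origin.
A late piece can be exposed only by lowering all the earlier ones, and a point of $\Delta$ has too little mass to do so without knowing their coordinates.

\begin{lemma}
\label{lem:depth}
For all $d \geq 1$ and $q \geq 1$, we have
\begin{equation*}
\cR(\Delta, q, 1/4) \geq \sqrt{\frac{d}{32 \lceil \log_2 (2qd) \rceil}} - 1.
\end{equation*}
\end{lemma}

\begin{proof}
Let $r := \lceil \log_2 (2qd) \rceil$ and $n := \lfloor \sqrt{rd/8} \rfloor$.
Consider a deterministic $q$-parallel algorithm with $R$ rounds, and suppose that
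\begin{equation}
\label{eq:few}
2 r (R + 1) \leq n.
\end{equation}
Then $n^2 \leq rd/8 \leq nd/16$, so that $R + 1 \leq n \leq d/16$.
We regard the output as a single query in round $R + 1$.

We run the algorithm against a modified oracle, which in round $t$ uses only the pieces $\psi_0, \dotsc, \psi_{2rt}$.
In this run, the queries of round $t$ depend only on $\pi(1), \dotsc, \pi(2r(t-1))$.
Call a query $x$ of round $t$ \emph{blocked} if
\begin{equation*}
x_{\pi(j)} < \frac{r}{2 n^2}
\quad \mbox{for some } j \mbox{ with } 2r(t-1) < j \leq 2r(t-1) + r.
\end{equation*}
A point of $\Delta$ has at most $2 n^2 / r \leq d/4$ coordinates that are at least $r / (2n^2)$.
Given $\pi(1), \dotsc, \pi(j-1)$, the coordinate $\pi(j)$ is uniform on a set of at least $d/2$ elements.
Exposing the $r$ relevant coordinates one at a time, we see that each query fails to be blocked with probability at most $2^{-r}$.
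There are at most $Rq + 1 \leq qd$ queries.
Hence all of them are blocked with probability at least $1/2$.

If $x$ is a blocked query of round $t$, with witness $j$, then
\begin{equation*}
\psi_j(x) > 1 - \frac{2r(t-1) + r}{2n} - \frac{r}{2n} = 1 - \frac{rt}{n}.
\end{equation*}
On the other hand, $x \geq 0$ implies $\psi_{j'}(x) \leq 1 - j'/(2n) < 1 - rt/n$ for every $j' > 2rt$.
None of the omitted pieces is active at $x$, so the modified oracle gives the true answer.
When all queries are blocked, induction over the rounds shows that the modified run coincides with the true run.
By \eqref{eq:few}, the output $x$ then satisfies
\begin{equation*}
f_\pi(x) > 1 - \frac{r(R+1)}{n} \geq \frac{1}{2}.
\end{equation*}
The success probability is thus at most $1/2$.

Consequently, an algorithm that succeeds with probability $2/3$ must violate \eqref{eq:few}.
This means $2r(R+1) \geq n + 1 > \sqrt{rd/8}$, which is the asserted bound.
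\end{proof}

\subsection{Optimal parallel complexity}

Combining the upper and lower bounds gives the main result of the paper.

\begin{theorem}
\label{thm:main}
There are absolute constants $c, C, \beta > 0$ such that, for all $d \geq 16$, $q \geq 1$ and $\varepsilon \in (0, 1/4]$,
\begin{equation*}
c \left( \frac{d}{q \log d} + \sqrt{\frac{d}{\log (qd)}} \right) - 1
\leq \cR_d(q, \varepsilon)
\leq C \left( \frac{d}{q \varepsilon^2} + \sqrt{\frac{d}{\varepsilon}} \right) \log^\beta \frac{d}{\varepsilon}.
\end{equation*}
In particular, for fixed $\varepsilon \in (0, 1/4]$ and $q \leq d^{O(1)}$, the following statements hold.
\begin{enumerate}[(i)]
\item The worst-case number of rounds is $\cR_d(q, \varepsilon) = \widetilde{\Theta}(d/q + \sqrt{d})$, and the simplex attains this order.
\item The least worst-case work among algorithms of depth $\widetilde{O}(\sqrt{d})$ is $\widetilde{\Theta}(d)$, which is also the least work without any restriction on the depth.
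\end{enumerate}
\end{theorem}

\begin{proof}
The upper bound is Theorem~\ref{thm:upper}.
A $q$-parallel algorithm with $R$ rounds makes at most $qR$ queries, so Lemma~\ref{lem:work} gives $R = \Omega(d / (q \log d))$ on the simplex.
Averaging this estimate with that of Lemma~\ref{lem:depth} proves the lower bound and statement~(i).
Statement~(ii) follows from Theorem~\ref{thm:upper} with $q = \lceil \sqrt{d} \rceil$ and from Lemma~\ref{lem:work}.
\end{proof}

Up to logarithmic factors, the worst-case speedup is therefore linear in the number of processors until $q$ reaches $\sqrt{d}$, and polynomially many additional processors bring no further gain.
The same conclusions hold when $1/\varepsilon$ is polylogarithmic in $d$, and they hold up to factors $d^{o(1)}$ when $\varepsilon = d^{-o(1)}$.

\section{Conclusion}
\label{sec:conclusion}

We have determined, up to logarithmic factors, the parallel oracle complexity of minimizing a bounded convex function over an arbitrary convex body at fixed accuracy.
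In this regime there is no tradeoff between depth and work.
The Steiner points of the localization sets travel a total distance $\widetilde{O}(d)$.
Averaging with weight of order $1/\sqrt{d}$ shrinks this to a distance that $\widetilde{O}(\sqrt{d})$ Gaussian batches can cover, and it needs only $\widetilde{O}(\sqrt{d})$ stages to converge.

Three questions are not settled by our analysis.
The first is whether depth $\widetilde{O}(\sqrt{d})$ and work $\widetilde{O}(d)$ can be achieved together for all convex functions when $\varepsilon$ is polynomially small.
The second is the optimal depth at fixed accuracy for symmetric bodies, where Lemma~\ref{lem:depth} does not apply and the exponent lies between $1/3$ and $1/2$.
The third is whether the computation between rounds, which is sequential in BSL and is not charged in our model, can also be carried out in small depth.

\end{document}
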